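\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}

\title[Squares in Generalized Progressions]{Squares in Generalized Arithmetic
Progressions and Galois Representations}
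\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a generalized arithmetic progression of rank two with $V$ terms
contains $O(V^{1/2+\epsilon})$ squares, uniformly in its initial term and its
steps. Over a number field containing the $k$-th roots of unity, we obtain the
sharp exponent $1/k$ for $k$-th powers in progressions. Both results are
unconditional. In every rank $r$, we show that the $abc$ conjecture in bounded
degree implies the Bombieri--Lang conjecture for the variety of progressions
with squares in more than $4^r$ prescribed positions.
\end{abstract}

\maketitle

\section{Introduction}

This paper bounds the number of squares in a generalized arithmetic progression
of integers, or GAP,
\[
  \{a+q_1v_1+\dots+q_rv_r : 1\le v_i\le N_i\},
\]
in terms of its \emph{rank} $r$ and its \emph{volume} $V=N_1\cdots N_r$ alone.
Hulse, Kuan, Lowry-Duda and Walker~\cite{HKLW} count the progressions that
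consist entirely of squares. By Fermat's theorem these have at most three terms.
For larger progressions one asks instead how many of the terms can be squares.
Rudin~\cite{Rudin} conjectured the bound $O(V^{1/2})$ in rank one, and
conjectures of Ruzsa and Chang on sumsets of squares predict
$O(V^{1/2+\epsilon})$ in each fixed rank. (See~\cite{CG} for a survey.)

In rank one, Bombieri, Granville and Pintz~\cite{BGP} obtained the exponent
$2/3$, and Bombieri and Zannier~\cite{BZ} lowered it to $3/5$. Bourgain and
Demeter~\cite{BD} obtained the predicted exponent $1/k$ for $k$-th powers when
the step has few divisors. Kravatskiy~\cite{Krav} has deduced Rudin's conjecture
from the $abc$ conjecture. Squares in GAPs are studied in~\cite{SS,Heg}. In rank
two, applying~\cite{BZ} row by row gives the exponent $4/5$, and Rudin's
conjecture itself would give only $3/4$. Our principal result,
Theorem~\ref{thm:ranktwo}, gives the optimal exponent $1/2$.

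The difficulty is that the steps may be arbitrarily large. A step, or a short
combination of steps, may then be divisible by every prime that a sieve could
use. We show that a progression whose step has this property contains very few
squares, by comparing two Galois representations with small ramification. In
the absence of such a direction, we show that a square sieve succeeds whatever
the size of the steps.

\section*{Outline of Paper and Results}

Section~\ref{sec:conn} relates our results to sumsets and to rational points.
In Section~\ref{sec:reps} we attach two Galois representations to a progression
containing many powers. In Section~\ref{sec:primes} we use them to prove that
few small primes divide the step. Section~\ref{sec:ranktwo} contains the proof
of the main theorem.

\begin{theorem*}[Theorem~\ref{thm:ranktwo}]
For any $\epsilon>0$, a GAP of rank at most two and volume $V$ contains
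$O_\epsilon(V^{\frac12+\epsilon})$ squares.
\end{theorem*}

In Section~\ref{sec:powers} we treat higher powers. Write $\|n\|$ for the
largest absolute value of a conjugate of $n$.

\begin{theorem*}[Theorem~\ref{thm:powers}]
Let $k\ge3$, and let $K$ be a number field containing the $k$-th roots of unity.
Let $R\ge1$ and $N=R^{[K:\Q]}$. For all $a\in K$ and $q\in K^\times$, there are
$O_{K,k,\epsilon}(N^{\frac1k+\epsilon})$ integers $n\in\OO_K$ with $\|n\|\le R$
for which $a+qn$ is a $k$-th power in $K$.
\end{theorem*}

The progressions $\{1,\dots,V\}$ and $\{n:\|n\|\le R\}$ show that both exponents
are best possible. In Section~\ref{sec:higher} we turn to arbitrary rank, where
our result is conditional.

\begin{theorem*}[Theorem~\ref{thm:higher}, for squares]
Assume the $abc$ conjecture in bounded degree. Fix more than $4^r$ positions in
$\Z^r$. Then the points $(a:q_1:\dots:q_r)\in\PP^r(\Q)$ that give squares in all
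these positions are not Zariski dense.
\end{theorem*}

A proof of $abc$ has been announced by Alp\"oge, Anonymous and Claude. We know
that work only through its use in~\cite{Buchi}, and nothing below relies on it.
We do not reach the exponent $1/2$ in rank three or more, and we do not prove
the conjectures of Ruzsa and Chang.

\section{Connections to Sumsets and Rational Points}\label{sec:conn}

\subsection{Sets with small doubling}

Theorem~\ref{thm:ranktwo} extends the square-root bound to all sets whose
doubling constant is less than $8$.

\begin{corollary}
A GAP of rank $r\ge2$ and volume $V$ contains
$O_{r,\epsilon}(V^{1-1/r+\epsilon})$ squares. If $A\subset\Z$ is finite and
$|A+A|\le\kappa|A|$, then $A$ contains
$O_{\kappa,\epsilon}(|A|^{1-1/r+\epsilon})$ squares, where
$r=\max(2,\lfloor\log_2\kappa\rfloor)$.
\end{corollary}

\begin{proof}
The two longest sides have product at least $V^{2/r}$. Apply
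Theorem~\ref{thm:ranktwo} to each slice parallel to them. By the Freiman--Bilu
theorem~\cite{GT}, the set $A$ is covered by $O_\kappa(1)$ GAPs of rank at most
$\lfloor\log_2\kappa\rfloor$ and volume $O_\kappa(|A|)$.
\end{proof}

For comparison, the uniformity conjecture for curves gives the bound
$O((\kappa|A|)^{3/4})$~\cite{MRSW}.

\subsection{Rational points}

Suppose that $a+qn$ is a nonzero $\ell$-th power for each $n$ in a set $S$, and
put $x=-a/q$. Then
\begin{equation}\label{eq:class}
  \text{the numbers $x-n$, $n\in S$, are nonzero, and their ratios are
  $\ell$-th powers.}
\end{equation}
Thus $x$ lifts to a rational point on an abelian cover of the line branched over
$S$. So does $\infty$, which corresponds to a constant progression. The primes
useless for sieving are those with $v_p(x)<0$, that is, those at which $x$ and
$\infty$ meet.

This argument sees only collinear positions, which is why it stops at rank two.
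A box of side $L$ in $\Z^3$ contains $\gg L^2$ points with no three collinear.
Positions in general position lead to smooth complete intersections of diagonal
quadrics. These are simply connected, and so carry no local systems of the kind
we use. Section~\ref{sec:higher} approaches them by another route.

\section{The Pair of Galois Representations}\label{sec:reps}

Fix a prime $\ell$. Put $d=\ell$ if $\ell$ is odd and $d=4$ if $\ell=2$. Fix a
number field $K$ containing a primitive $d$-th root of unity $\zeta$, and set
\[
  m=3d-1,\qquad \nu=m-1,\qquad E=\Q_\ell(\zeta).
\]
In this section and the next, constants may depend on $\ell$ and $K$. We write
$G_F$ for the absolute Galois group of a field $F$, and $h$ for the logarithmic
height. The construction below is a variant of the Kodaira--Parshin construction
used by Faltings~\cite{Fal}.

\subsection{Background on cyclic covers}

Let $U$ be the space of $m$-tuples $\mathbf t$ of distinct points on the affine
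line, over $\OO_K[1/\ell]$. The curve
\[
  y^d=(X-t_1)\cdots(X-t_m)
\]
is a cyclic cover of $\PP^1$ with exponent $1$ at each of $t_1,\dots,t_m,\infty$.
Let $A_{\mathbf t}$ be the part of its Jacobian on which $y\mapsto\zeta y$ acts
through primitive $d$-th roots of unity. Then $H^1(A_{\mathbf t},\Q_\ell)$ is an
$E$-vector space of dimension $\nu$, and these spaces form a lisse sheaf on $U$.
We use two facts about it.

\begin{enumerate}
\item[(a)] Its geometric monodromy is, up to duality, the reduced Burau
representation of the pure braid group at a primitive $d$-th root of unity. A
loop of one branch point around another acts as a complex reflection of order
$\ell$. The monodromy preserves a nondegenerate indefinite Hermitian form over
$\Q(\zeta)$, which comes from the polarization~\cite{McM}.
\item[(b)] For $d\ge3$ and $m-1\ge2d$, the image of this representation is an
arithmetic subgroup of the unitary group of that form~\cite{Ven}.
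\end{enumerate}

Let $\cG\subset\PGL_\nu(E)$ be the image of $\pi_1(U_K)$, and let $\Gamma$ be
the normal subgroup given by the image of $\pi_1(U_{\overline K})$.

\begin{lemma}\label{lem:mono}
The group $\Gamma$ is pro-$\ell$ and open in $\cG$, and its Lie algebra
$\mathfrak g$ is simple over $\Q_\ell$. Every open subgroup of $\Gamma$ is
absolutely irreducible.
\end{lemma}

\begin{proof}
At the parameter $1$, the Burau representation factors through the symmetric
group. Hence pure braids act trivially modulo $1-\zeta$, and $\Gamma$ is
pro-$\ell$. By (b) and the Borel density theorem, the Zariski closure of any
subgroup of finite index in the monodromy contains the special unitary group.
This gives irreducibility. Only one prime of $\Q(\zeta+\zeta^{-1})$ lies above
$\ell$, so the $\ell$-adic Lie algebra $\mathfrak{su}$ of the special unitary
group is simple over $\Q_\ell$. By Zariski density $\mathfrak g$ is a nonzero
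ideal of it, so $\mathfrak g=\mathfrak{su}$. Finally, $\cG$ preserves the
polarization up to scalars, so its Lie algebra is also contained in
$\mathfrak{su}$.
\end{proof}

\begin{lemma}\label{lem:kummer}
There is a finite extension $K_1/K$ with the following property. If
$F\supset K_1$ is a number field, $\mathbf t\in U(K)$, and the differences
$t_i-t_j$ $(i<j)$ are independent in $F^\times/F^{\times\ell}$, then the
specialization $G_F\to\cG$ at $\mathbf t$ has image $\Gamma$.
\end{lemma}

\begin{proof}
Choose $K_1$ so that $\pi_1(U_{K_1})$ has image $\Gamma$. Each of the finitely
many characters of $\Gamma$ of order $\ell$ is then the Kummer character of a
unit $c\prod(t_i-t_j)^{e_{ij}}$, where $c$ is constant and the $e_{ij}$ are not
all divisible by $\ell$. Enlarge $K_1$ so that each $c$ is an $\ell$-th power.
By hypothesis, no such character is trivial on the image of $G_F$. As $\Gamma$
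is pro-$\ell$, this image is all of $\Gamma$.
\end{proof}

\subsection{Specializing at $x$ and $\infty$}

Let $N\ge2$, and let $T=(n_1,\dots,n_m)$ consist of distinct elements of $\OO_K$
with $\|n_i\|\le N$. Let $x\in K$ satisfy~\eqref{eq:class} for these $n_i$. Put
$\Delta_T=\ell\prod_{i<j}(n_i-n_j)$ and
\[
  s_i(z)=\frac{(n_i-n_1)(z-n_2)}{z-n_i}.
\]
Then
\begin{equation}\label{eq:diff}
  s_i(z)-s_j(z)=(n_i-n_j)\,\frac{(z-n_1)(z-n_2)}{(z-n_i)(z-n_j)},
\end{equation}
so $\mathbf s=(s_i)$ is a morphism $\PP^1\smallsetminus T\to U$ over
$\OO_K[1/\Delta_T]$. For $z\in\{x,\infty\}$, let $\rho_z$ be the representation
of $G_K$ on $H^1(A_{\mathbf s(z)},\Q_\ell)$, and let $\bar\rho_z:G_K\to\cG$ be
its projectivization.

\begin{lemma}\label{lem:local}
Let $\fp\nmid\Delta_T$. Then $\bar\rho_x$ and $\bar\rho_\infty$ are unramified
at $\fp$. If $v_\fp(x)<0$, then their Frobenius elements at $\fp$ are conjugate.
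\end{lemma}

\begin{proof}
Since the sheaf is lisse on $\PP^1\smallsetminus T$ over $\OO_\fp$, the only
case needing proof is that of $\bar\rho_x$ when $x\equiv n_i\bmod\fp$.

The configuration $(\mathbf s(z),\infty)$ is projectively equivalent to $(T,z)$.
So our curve is a twist, by a $\mu_d$-torsor, of $y^d=(X-z)\prod_j(X-n_j)$. By
(a), the projective monodromy around $z=n_i$ has order $\ell$. By Abhyankar's
lemma, the projective local system extends across $z=n_i$, locally over
$\OO_\fp$, after adjoining $(z-n_i)^{1/\ell}$. Now $v_\fp(x-n_j)=0$ for
$j\ne i$, so $\ell$ divides $v_\fp(x-n_i)$ by~\eqref{eq:class}. Hence $x$ lifts
to this cover over an unramified extension of $K_\fp$.
\end{proof}

Call $T$ \emph{free over} a finite extension $F/K$ if the differences $n_i-n_j$
$(i<j)$ are independent modulo $\ell$-th powers in $FK_1$. The last factor
in~\eqref{eq:diff} is an $\ell$-th power at $z=x$ and at $z=\infty$. So
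Lemma~\ref{lem:kummer} shows that
\begin{equation}\label{eq:big}
  \bar\rho_x(G_F)\supset\Gamma\quad\text{and}\quad
  \bar\rho_\infty(G_F)\supset\Gamma\qquad\text{if $T$ is free over $F$.}
\end{equation}

\subsection{Excluding isogenies}

Let $H\subset\cG\times\cG$ be the image of $(\bar\rho_x,\bar\rho_\infty)$, and
define a class function on $\cG\times\cG$ by
\[
  f(g_1,g_2)=\frac{(\tr g_1)^\nu}{\det g_1}-\frac{(\tr g_2)^\nu}{\det g_2}.
\]
The function $(\tr g)^\nu/\det g$ is the character of a faithful representation
of $\PGL_\nu$. We may therefore fix an embedding
$\cG\times\cG\subset\GL_D(\Z_\ell)$ in which $f$ is a $\Q_\ell$-linear function
of the matrix entries.

\begin{proposition}\label{prop:isog}
There is a constant $C_1$ such that, if $T$ is free over $K$ and
$h(x)>C_1\log N$, then $f$ vanishes identically on no nonempty open subset of
$H$.
\end{proposition}

\begin{proof}
Suppose that $f$ vanishes on the image of a coset $\sigma G_F$, with $F/K$
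finite. We are free to shrink this coset. By~\eqref{eq:big} and
Lemma~\ref{lem:mono}, both $\rho_x$ and $\rho_\infty$ are absolutely irreducible
on every open subgroup of $G_K$. In particular, by Burnside's theorem, we may
assume that $\tr\rho_\infty$ has no zero on $\sigma G_F$.

By (a), the $\ell$-th power of the determinant of our sheaf is geometrically
constant. Thus $\det\rho_x/\det\rho_\infty$ has finite order. It follows that
$\tr\rho_x/\tr\rho_\infty$ takes finitely many values on $\sigma G_F$, and we
may assume that it is constant. If $\rho_x$ and $\rho_\infty$ were not
isomorphic on $G_F$, then the image of $\sigma G_F$ would span
$M_\nu(E)\times M_\nu(E)$, contrary to this linear relation. So they are
isomorphic on $G_F$. By Faltings' theorem~\cite{Fal}, the abelian varieties
$A_{\mathbf s(x)}$ and $A_{\mathbf s(\infty)}$ are isogenous over $\overline K$,
and hence over an extension of bounded degree.

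Both have polarizations of bounded degree, and $A_{\mathbf s(\infty)}$ has
stable Faltings height $O(\log N)$. By Masser and W\"ustholz~\cite{MW}, there is
an isogeny between them of degree $O((\log N)^{O(1)})$. Therefore
$A_{\mathbf s(x)}$ has Faltings height $O(\log N)$, and by~\cite{Fal} its point
in the moduli space $\mathcal M$ of polarized abelian varieties has height
$O(\log N)$.

It remains to recover the height of $x$. The projective geometric monodromy
factors through $\pi_1(\mathcal M_{0,m+1})$. For fixed $T$, the loops in $z$
form a normal subgroup of this group, and their image contains a reflection. By
Zariski density this image is infinite, so the family $A_{\mathbf s(z)}$ is not
isotrivial. Thus the morphism $(T,z)\mapsto(T,A_{\mathbf s(z)})$ to
$U\times\mathcal M$ has finite fibres. For such a morphism the height of a point
is bounded linearly by the height of its image. Hence $h(x)=O(\log N)$.
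\end{proof}

\section{Primes in the Denominator}\label{sec:primes}

The goal of this section is the following theorem, in which $x$ may have any
height.

\begin{theorem}\label{thm:primes}
Let $\eta,\delta>0$, and let $N$ be large in terms of $\eta,\delta,\ell,K$. Let
$S\subset\OO_K$ consist of at least $N^\eta$ integers $n$ with $\|n\|\le N$, and
let $x\in K$ satisfy~\eqref{eq:class}. Then for every $Y\ge N^\eta$,
\[
  \#\{\fp:\Nm\fp\le Y,\ v_\fp(x)<0\}\le\frac{\delta Y}{\log Y}.
\]
\end{theorem}

We detect these primes in an extension of bounded degree and apply a Chebotarev
theorem valid for all but a few fields. We then choose $T\in S^m$ so that the
exceptional fields do no harm.

\subsection{Two lemmas on compact groups}

The first lemma uses the algebra spanned by a group, as in the Faltings--Serre
method (see~\cite{Fal}). Its point is that the index does not depend on $H$.

\begin{lemma}\label{lem:dev}
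Let $H\subset\GL_D(\Z_\ell)$ be a closed subgroup, and let $f:M_D(\Q_\ell)\to E$
be a linear map that vanishes identically on no nonempty open subset of $H$. For
each $\delta>0$ there is an open normal subgroup $H'$ of $H$, of index
$O_{D,\delta}(1)$, such that a proportion at most $\delta$ of the cosets of $H'$
contain a zero of $f$.
\end{lemma}

\begin{proof}
Let $H_1=H\cap(1+\ell^2M_D(\Z_\ell))$, and let $\cA$ be its $\Z_\ell$-span. This
is a ring normalized by $H$. By Nakayama's lemma it is spanned by elements
$h_1,\dots,h_R\in H_1$, with $R=D^2$. For $g\in H$, let $c_g$ be a value of $f$
on $g\cA$ of largest absolute value. It is nonzero by hypothesis, and $|c_g|$
depends only on $gH_1$. Define
\[
  \phi_g(t_1,\dots,t_R)=c_g^{-1}f(gh_1^{t_1}\cdots h_R^{t_R}),
  \qquad t_i\in\Z_\ell .
\]
This function has supremum $1$.

For $h\in H_1$, the Cayley--Hamilton theorem applied to $(h-1)/\ell^2$ shows
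that $(h-1)^i\in\ell^{2i-2D}\cA$. Hence the coefficient of $t^j$ in
$h^t=\sum_i\binom ti(h-1)^i$ lies in $\ell^{j-2D}\cA$. So $\phi_g$ is a power
series whose coefficients of degree $j$ have absolute value at most
$\ell^{2DR-j}$. The power series over $E$ with these bounds and with supremum
$1$ form a compact set in the uniform norm, and each has a zero set of measure
zero. Hence there is $s=s(D,\delta)$ such that each of them has absolute value
at most $\ell^{-s}$ only on a set of measure at most $\delta$.

Averaging over $g$, and using the invariance of Haar measure, we find that
\[
  \{g\in H:|f(g)|\le\ell^{-s}|c_g|\}
\]
has measure at most $\delta$. Put $H'=H_1\cap(1+\ell^s\cA)$. The displayed set
contains every coset of $H'$ on which $f$ has a zero, and
$[H:H']\le\ell^{(s+2)D^2}$.
\end{proof}

\begin{lemma}\label{lem:index}
There is a constant $C_0$ with the following property. Let $H$ be a closed
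subgroup of $\cG\times\cG$, and let $H^*$ be a closed normal subgroup of $H$
whose two projections both contain $\Gamma$. Then $[H:H^*]\le C_0$.
\end{lemma}

\begin{proof}
Let $1\times M$ and $1\times M^*$ be the intersections of $H$ and $H^*$ with
$1\times\cG$. Then $[H:H^*]\le[\cG:\Gamma][M:M^*]$, and $M^*\supset[M,\Gamma]$
by normality.

Choose a $\cG$-stable lattice $\mathfrak u\subset\mathfrak g$ so small that the
sets $U_j=\exp(\ell^j\mathfrak u)$, $j\ge0$, are uniform open subgroups of
$\cG$. For $X\in\mathfrak u\smallsetminus\ell\mathfrak u$, the vectors
$\Ad(\gamma)X-X$ with $\gamma\in\Gamma$ span a nonzero ideal of $\mathfrak g$,
hence all of it. By compactness their $\Z_\ell$-span contains
$\ell^c\mathfrak u$, with $c$ independent of $X$.

If $M\cap U_0=1$ we are done. Otherwise let $j$ be maximal with
$M\cap U_0\subset U_j$, and choose $\exp(\ell^jX)\in M$ with
$X\in\mathfrak u\smallsetminus\ell\mathfrak u$. Put $i=j+c+1$. In the abelian
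group $U_i/U_{2i}\cong\ell^i\mathfrak u/\ell^{2i}\mathfrak u$, the commutator of
$\gamma$ with $\exp(\ell^iX)\in M$ is $\ell^i(\Ad(\gamma)X-X)$. Hence
$M^*U_{2i}\supset U_{i+c}$. Since $U_{2i}$ lies in the Frattini subgroup of
$U_{i+c}$, we get $M^*\supset U_{i+c}$. Therefore
$[M:M^*]\le[\cG:U_0]\,\ell^{(2c+1)\dim\mathfrak g}$.
\end{proof}

\subsection{Most tuples are free}

\begin{lemma}\label{lem:free}
Let $S$ be as in Theorem~\ref{thm:primes}, and let $[F:K]\le B$. All but a
proportion $O_{B,\eta}(N^{-\eta/3})$ of the tuples $T\in S^m$ have distinct
entries and are free over $F$.
\end{lemma}

\begin{proof}
Repeated entries occur with probability $O(N^{-\eta})$. Only $O_B(1)$ classes of
$K^\times/K^{\times\ell}$ become trivial in $FK_1$. So it suffices to bound the
proportion $\beta$ of $T$ for which
\[
  \Pi(T)=\prod_{i<j}(n_i-n_j)^{e_{ij}}
\]
lies in a given class, where $0\le e_{ij}<\ell$ and, say, $e_{12}\ne0$. Fix one
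such tuple $T_0$.

Put $Z=N^{\eta/2}$. There are $W\asymp Z/\log Z$ primes with $Z<\Nm\fp\le2Z$,
and a nonzero difference of elements of $S$ is divisible by $O_\eta(1)$ of them.
Let $\chi_\fp$ be the $\ell$-th power residue symbol. For the tuples being
counted,
\[
  \sum_\fp\overline{\chi_\fp(\Pi(T_0))}\,\chi_\fp(\Pi(T))=W-O_\eta(1).
\]
Taking the mean square over all $T\in S^m$ gives
\[
  \beta W^2\ll W+\sum_{\fp\ne\fp'}
  \big|\mathbb E_T\,\chi_\fp\overline\chi_{\fp'}(\Pi(T))\big|.
\]
For fixed $n_3,\dots,n_m$, the expectation is a bilinear form in $n_1,n_2$ with
kernel $\psi(n_1-n_2)$, where $\psi$ is a primitive character modulo $\fp\fp'$.
On $\OO_K/\fp\fp'$ this kernel has operator norm at most $2Z$, by the evaluation
of Gauss sums. So the expectation is at most $2Z$ times the probability that two
random elements of $S$ are congruent modulo $\fp\fp'$. These probabilities sum
to at most $W^2/|S|+O_\eta(1)=O_\eta(1)$. Hence $\beta\ll Z/W^2\ll N^{-\eta/3}$.
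\end{proof}

\subsection{Proof of Theorem~\ref{thm:primes}}

We use the following consequence of a theorem of Lemke Oliver and
Smith~\cite[Theorem~1.9]{LOS}. Fix $B$ and $\epsilon>0$. Among the nontrivial
Galois extensions $L/K$ of degree at most $B$ and absolute discriminant at most
$X$, all but $O_{B,\epsilon}(X^\epsilon)$ satisfy
\begin{equation}\label{eq:cheb}
  \Big|\sum_{\Nm\fp\le Y}\chi(\mathrm{Frob}_\fp)\Big|
  \le\frac{Y}{\log Y}\,e^{-c\sqrt{\log Y}}
  \qquad\text{for all } Y\ge(\log X)^C
\end{equation}
and all faithful irreducible characters $\chi$ of $\Gal(L/K)$. Here $c,C>0$
depend on $B$ and $\epsilon$, and ramified primes are omitted. Call the
remaining fields \emph{exceptional}.

If $h(x)\le C_1\log N$, then only $O(\log N)$ primes have $v_\fp(x)<0$ and there
is nothing to prove. Assume otherwise. For each $T\in S^m$ free over $K$,
Proposition~\ref{prop:isog} allows us to apply Lemma~\ref{lem:dev} with
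$\delta/2C_0$ in place of $\delta$. We obtain a Galois extension $L_T/K$ with
group $H/H'$ and degree at most $B=B(\delta)$. The zeros of $f$ map onto a
conjugation-invariant set $\mathcal Z_T\subset\Gal(L_T/K)$ of density at most
$\delta/2C_0$. By Lemma~\ref{lem:local}, $L_T$ is unramified outside $\Delta_T$,
and
\[
  \mathrm{Frob}_\fp\in\mathcal Z_T\qquad\text{whenever }
  \fp\nmid\Delta_T\text{ and }v_\fp(x)<0 .
\]
In particular $L_T$ has discriminant at most $X=N^{O_\delta(1)}$.

Let $L_T^0$ be the compositum of $K$ and the exceptional subfields of $L_T$. It
is generated by at most $B$ of them. So if $\epsilon$ is small enough in terms
of $\delta$ and $\eta$, only $O(N^{\eta/4})$ fields occur as $L_T^0$. By
Lemma~\ref{lem:free}, some $T$ is free over every one of these fields. Fix such
a $T$. By~\eqref{eq:big}, Lemma~\ref{lem:index} applies to the image $H^*$ of
$G_{L_T^0}$, and so
\[
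  [L_T^0:K]=[H:H^*]\le C_0 .
\]

Expand the indicator function of $\mathcal Z_T$ in irreducible characters. Those
that factor through $\Gal(L_T^0/K)$ add up to the average of the indicator over
cosets of $\Gal(L_T/L_T^0)$. This average is everywhere at most
$C_0\cdot\delta/2C_0=\delta/2$. Every other character is a faithful character
for a subfield not contained in $L_T^0$, so it satisfies~\eqref{eq:cheb}. Only
$O(\log N)$ primes divide $\Delta_T$. By the prime ideal theorem, the number of
primes in question is at most $(\delta/2+o(1))Y/\log Y$. \qed

\section{Application to Progressions of Rank Two}\label{sec:ranktwo}

\subsection{Statement of result}

\begin{theorem}\label{thm:ranktwo}
For any $\epsilon>0$, a GAP of rank at most two and volume $V$ contains
$O_\epsilon(V^{\frac12+\epsilon})$ squares.
\end{theorem}

Write $F(v)=a+q_1v_1+q_2v_2$ on the box $[1,N_1]\times[1,N_2]$, with
$N_1\ge N_2$. If $F$ is not injective on the box, then $(q_1,q_2)$ is
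proportional to a vector $(w_2,-w_1)$ with $|w_i|<N_i$, and the GAP lies in an
ordinary progression of length $2V$. So we assume that $F$ is injective. Let $S$
be the set of $v$ in the box for which $F(v)$ is a nonzero square.

Fix an integer $t>1/\epsilon$, on which constants may depend, and take $V$
large. Put $Y=V^{1/2t}$, and let $\cP$ be the set of primes $p\equiv1\bmod4$ in
$(Y,2Y]$. For $p\in\cP$, divide $F$ by the largest power of $p$ dividing all of
$a,q_1,q_2$, and reduce modulo $p$. This gives a nonzero affine function $F_p$,
with linear part $\lambda_p$. For $v\in S$ the value $F_p(v)$ is a square in
$\mathbb F_p$, possibly zero.

\begin{lemma}\label{lem:line}
Fix $\delta>0$. If $F_p$ is a nonzero constant on a line in $\Z^2$ for at least
$\delta|\cP|$ primes $p\in\cP$, then for large $V$ that line contains at most
$Y$ points of $S$.
\end{lemma}

\begin{proof}
Suppose not, and write the line as $\{v_0+nw\}$ with $v_0\in S$ and $w$
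primitive. Then $F(v_0+nw)=a'+q'n$ with $q'\ne0$, and $v_p(a')<v_p(q')$ for the
given primes. This contradicts Theorem~\ref{thm:primes} with $K=\Q(i)$,
$\ell=2$, $N=V$, $\eta=1/2t$ and $x=-a'/q'$.
\end{proof}

We also use Montgomery's large sieve~\cite{Mon}, with products of $t$ primes of
$\cP$ as moduli. It gives the following bound.

\begin{lemma}\label{lem:ls}
Fix $\delta>0$. A set of integers of size $O(V)$ that omits $(p-1)/2$ classes
modulo $p$, for at least $\delta|\cP|$ primes $p\in\cP$, has
$O(V^{1/2}(\log V)^t)$ elements.
\end{lemma}

\subsection{Degenerate directions}

Suppose that $\lambda_p=0$ for at least half of the primes in $\cP$. Then
Lemma~\ref{lem:line} applies to each row, and $|S|\le N_2Y\le V^{1/2}Y$. From
now on we assume that $\cP'=\{p\in\cP:\lambda_p\ne0\}$ contains at least half of
$\cP$.

In rank one we may take $N_2=1$ and $q_2=0$, and Lemma~\ref{lem:ls} then
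finishes the proof. Consequently
\begin{equation}\label{eq:rankone}
  \text{every line contains $O(V^{\frac12+\epsilon})$ points of $S$.}
\end{equation}

For a primitive vector $w\in\Z^2$, put
\[
  \sigma(w)=\max\big(1,\ |w_1|\sqrt{N_2/N_1},\ |w_2|\sqrt{N_1/N_2}\big),
  \qquad
  \cP_w=\{p\in\cP':\lambda_p(w)=0\}.
\]
Let $\mathcal W$ be the set of primitive $w$, up to sign, with
$\sigma(w)\le4^t\sqrt V$. For distinct $w,w'\in\mathcal W$, each prime of
$\cP_w\cap\cP_{w'}$ divides the nonzero integer $\det(w,w')=O(V)$. Hence
\begin{equation}\label{eq:overlap}
  |\cP_w\cap\cP_{w'}|\le2t.
\end{equation}

Suppose that $|\cP_w|>|\cP'|/2t$ for some $w\in\mathcal W$. The lines parallel
to $w$ that meet the box are indexed by the integer $\det(w,v)=O(V)$. For
$p\in\cP_w$, the function $F_p$ is a nonconstant affine function of this index.
By Lemma~\ref{lem:ls}, only $O(V^{1/2}(\log V)^t)$ of these lines meet $S$. On
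at most one of them does $F_p$ vanish for more than two thirds of the primes in
$\cP_w$, since two distinct indices are congruent modulo at most $2t$ of these
primes. Apply~\eqref{eq:rankone} to that line and Lemma~\ref{lem:line} to the
others. This proves the theorem in this case.

\subsection{The generic case}

Now suppose that $|\cP_w|\le|\cP'|/2t$ for every $w\in\mathcal W$. We use a
high-moment form of Heath-Brown's square sieve~\cite{HB}. The primes are first
arranged so that no direction dominates more than one factor.

\begin{lemma}\label{lem:groups}
There are disjoint sets $\cP_1,\dots,\cP_t\subset\cP'$, each of size at least
$|\cP'|/2t$, such that every $w\in\mathcal W$ satisfies
$|\cP_w\cap\cP_j|\le2t\sqrt Y$ for all but at most one $j$.
\end{lemma}

\begin{proof}
Call $w$ \emph{rich} if $|\cP_w|\ge2t\sqrt Y$. There are fewer than $\sqrt Y$
rich vectors. Indeed, by~\eqref{eq:overlap}, any $J=\lceil\sqrt Y\rceil$ of them
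would account for at least $2tJ\sqrt Y-tJ(J-1)\ge Y$ primes.

Assign each prime that lies in a rich set $\cP_w$ to one such $w$. The primes
assigned to one $w$ form a block, and each remaining prime of $\cP'$ is a block
by itself. All blocks have size at most $|\cP'|/2t$. So we can greedily form $t$
disjoint unions of blocks, with sizes between $|\cP'|/2t$ and $|\cP'|/t$. If $w$
is rich, then by~\eqref{eq:overlap} at most $2t\sqrt Y$ primes of $\cP_w$ lie
outside its own block.
\end{proof}

Write $\chi_p(v)=\big(\frac{F_p(v)}{p}\big)$. For each $j$, consider the points
of the box at which $F_p$ vanishes for more than three quarters of the primes in
$\cP_j$. Any three of them are collinear modulo more than $|\cP_j|/4$ primes,
and hence are collinear. By~\eqref{eq:rankone} we may discard these points. At
each point $v$ of the remaining set $S'$ we have
$\sum_{p\in\cP_j}\chi_p(v)\ge|\cP_j|/4$ for all $j$.

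Fix a nonnegative Schwartz function $\Phi$ with $\Phi\ge1$ on $[0,1]$ and with
$\widehat\Phi$ supported in $[-1,1]$. For a product $n$ of distinct primes of
$\cP'$, put
\[
  \Sigma(n)=\sum_{v\in\Z^2}\Phi\Big(\frac{v_1}{N_1}\Big)
  \Phi\Big(\frac{v_2}{N_2}\Big)\prod_{p\mid n}\chi_p(v).
\]
For every $v$ we have
\[
  0\le\Big(\sum_{p\in\cP_j}\chi_p(v)\Big)^2
  \le|\cP_j|+\sum_{\substack{p,p'\in\cP_j\\p\ne p'}}\chi_p(v)\chi_{p'}(v).
\]
Multiplying over $j$ and summing against the weight gives
\begin{equation}\label{eq:sieve}
  |S'|\Big(\frac{Y}{\log Y}\Big)^{2t}
  \ll\sum_{J\subset\{1,\dots,t\}}Y^{t-|J|}\sum_{n\in\mathcal N_J}|\Sigma(n)|,
\end{equation}
where $\mathcal N_J$ consists of the products having two distinct primes from
$\cP_j$ for each $j\in J$.

\begin{lemma}\label{lem:poisson}
If $|J|=s$, then $\sum_{n\in\mathcal N_J}|\Sigma(n)|\ll VY^{s+2}\log V$.
\end{lemma}

\begin{proof}
Trivially $\Sigma(n)\ll V$, which settles the case $s=0$. Let $s\ge1$, so that
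$n\asymp Y^{2s}$ and $n\le4^tV$, and apply Poisson summation modulo $n$. The
complete sum at a frequency $\xi\in\Z^2$ vanishes unless $\xi$ is a nonzero
multiple of $\lambda_p$ modulo every $p\mid n$, and then it has modulus
$n^{3/2}$. Only frequencies with $|\xi_i|\le n/N_i$ occur, and each contributes
$O(V/\sqrt n)$.

For such a frequency, $(\xi_2,-\xi_1)$ is a multiple of a primitive vector $w$
with $p\in\cP_w$ for all $p\mid n$, and $\sigma(w)\le\max(1,n/\sqrt V)$. Thus
$w\in\mathcal W$ and $\sigma(w)\ll Y^s$. If $\sigma(w)>1$, then $w$ accounts for
at most $2n/(\sigma(w)\sqrt V)\ll\sqrt n/\sigma(w)$ frequencies. If some $w$ has
$\sigma(w)=1$, we use the trivial bound for $\Sigma(n)$. In either case
\begin{equation}\label{eq:sigma}
  \Sigma(n)\ll\sum_w\frac{V}{\sigma(w)},
\end{equation}
where $w$ runs over the vectors just described.

We count the pairs $(n,w)$ with $\sigma\le\sigma(w)<2\sigma$, where
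$1\le\sigma\ll Y^s$. Put $u=\min(2s,\lceil2\log\sigma/\log Y\rceil)$, so that
$\sigma^2\ll Y^u\le Y\sigma^2$. The first $u$ prime factors of $n$ can be chosen
in at most $Y^u$ ways. They confine $w$ to a lattice of index at least $Y^u$,
inside a symmetric rectangle of area $O(\sigma^2)$. The lattice points in this
rectangle either lie on one line or number $O(1)$. So there are $O(1)$ choices
for the primitive vector $w$.

The other $2s-u$ primes lie in $\cP_w$. By Lemma~\ref{lem:groups}, all but two
of them can be chosen in $O(\sqrt Y)$ ways each. The number of pairs is
therefore
\[
  \ll Y^u\cdot Y^{(2s-u)/2+1}\le\sigma Y^{s+2}.
\]
Insert this in~\eqref{eq:sigma} and sum over dyadic $\sigma$.
\end{proof}

By~\eqref{eq:sieve} and Lemma~\ref{lem:poisson},
\[
  |S'|\ll VY^{2-t}(\log V)^{2t+1}=V^{\frac12+\frac1t}(\log V)^{2t+1}.
\]
Since $1/t<\epsilon$, this completes the proof of Theorem~\ref{thm:ranktwo}.
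\qed

\section{A Further Application: Higher Powers}\label{sec:powers}

\begin{theorem}\label{thm:powers}
Let $k\ge3$, and let $K$ be a number field containing the $k$-th roots of unity.
Let $R\ge1$ and $N=R^{[K:\Q]}$. For all $a\in K$ and $q\in K^\times$, there are
$O_{K,k,\epsilon}(N^{\frac1k+\epsilon})$ integers $n\in\OO_K$ with $\|n\|\le R$
for which $a+qn$ is a $k$-th power in $K$.
\end{theorem}

\begin{proof}
Let $S$ be the set of these $n$, omitting a possible zero of $a+qn$. Put
$x=-a/q$ and $Y=N^{1/k+\epsilon}$. We may assume that $|S|\ge N^{1/k}$. Since
$k$ is divisible by $4$ or by an odd prime, Theorem~\ref{thm:primes} applies
over $K$ for some $\ell\mid k$. Taking $\eta$ and $\delta$ arbitrarily small and
summing by parts, we find that
\[
  \sum_{\Nm\fp\le Y,\ v_\fp(x)<0}\frac{\log\Nm\fp}{\Nm\fp}=o(\log N),
\]
uniformly in $a$ and $q$.

Suppose that $\fp\nmid k$ and $v_\fp(x)\ge0$. Then $\Nm\fp\equiv1\bmod k$, and
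the nonzero residues of $x-n$, $n\in S$, lie in one coset of the $k$-th powers.
So $S$ occupies at most $1+\Nm\fp/k$ classes modulo $\fp$. As in Gallagher's
larger sieve~\cite{Gal}, counting the prime factors of $\prod_{n\ne n'}(n-n')$
gives
\[
  \sum_\fp\log\Nm\fp\,\Big(\frac{|S|^2}{1+\Nm\fp/k}-|S|\Big)
  \le|S|^2(\log N+O(1)),
\]
where the sum runs over these primes with $\Nm\fp\le Y$. The left side is
\[
  |S|^2(1+k\epsilon+o(1))\log N-O(|S|Y).
\]
Hence $|S|\ll Y$.
\end{proof}

\section{Progressions of Higher Rank}\label{sec:higher}

This section is independent of Sections~\ref{sec:reps}--\ref{sec:powers}, and we
release their notation.

\subsection{Statement of result}

Fix a number field $F$ and normalize heights relative to it. For an algebraic
point $P$, let $d(P)$ be the logarithm of the norm of the discriminant of
$F(P)/F$. For a divisor $D$, let $N^{(1)}(D,P)$ be the sum of
$\log\Nm\mathfrak P$ over the primes $\mathfrak P$ of $F(P)$ at which $P$ meets
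$D$, in a fixed model. Both quantities are to be divided by $[F(P):F]$.

\begin{conjecture}[Vojta]\label{conj}
Let $X/F$ be a smooth projective curve, and let $D$ be a reduced divisor with
$K_X+D$ ample. For $\epsilon>0$ and all points $P\notin D$ of bounded degree,
\[
  (1-\epsilon)h_{K_X+D}(P)\le d(P)+N^{(1)}(D,P)+O(1).
\]
\end{conjecture}

By~\cite[Theorem~2.1]{Moc}, this is equivalent to its case $X=\PP^1$,
$D=\{0,1,\infty\}$. That case is the $abc$ conjecture in bounded degree.

\begin{theorem}\label{thm:higher}
Assume Conjecture~\ref{conj}. Let $k\ge2$ and $r\ge1$. Let $L_1,\dots,L_m$ be
pairwise nonproportional linear forms on $\PP^r$ over $F$, with
\[
  m>\Big(\frac{2k}{k-1}\Big)^r .
\]
Then the points $x\in\PP^r(F)$ at which every ratio $L_i(x)/L_j(x)$ lies in
$F^{\times k}$ are not Zariski dense.
\end{theorem}

For progressions, take the forms $a+q_1v_1+\dots+q_rv_r$ attached to the
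positions $v$. The theorem also gives, under Conjecture~\ref{conj}, the
Bombieri--Lang conjecture for every smooth $r$-dimensional complete intersection
of diagonal quadrics in $\PP^{m-1}$ with $m>4^r$.

Pasten~\cite{Pas} applied Conjecture~\ref{conj} to the roots of a polynomial in
order to study B\"uchi's problem. In our terms this is the case where the $L_i$
lie on a rational normal curve in the dual space. We allow an arbitrary singular
curve. The usual upper bound for multipoint Seshadri constants then supplies a
suitable curve for every configuration.

\subsection{An inequality from a curve in the dual space}

\begin{proposition}\label{prop:curve}
Assume Conjecture~\ref{conj}. Let $C$ be a geometrically irreducible curve of
degree $n$ spanning the dual of $\PP^r$. Suppose that $C$ has multiplicity
$\mu_i\ge0$ at $L_i$, and that $C$ and its branches at the $L_i$ are defined
over $F$. Then for $\epsilon>0$ and all $x\in\PP^r(F)$ outside a proper closed
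subset,
\[
  \sum_i\mu_i\big(h(x)-N^{(1)}(L_i,x)\big)\le(2n+\epsilon)h(x)+O(1).
\]
\end{proposition}

\begin{proof}
Let $X$ be the normalization of $C$, of genus $g$, and let $\mathcal L$ be the
pullback of $\OO(1)$. Let $D$ be the sum of the points $Q\in X$ above the $L_i$,
and let $\mu_Q\le n$ be the multiplicity of the branch $Q$. Put
$M=\sum\mu_i=\sum\mu_Q$. The claim is trivial unless $M>2n$, and then
$\deg D\ge3$, so that $K_X+D$ is ample.

Each $x$ gives a section $s_x$ of $\mathcal L$, with a divisor $Z_x$ of degree
$n$. Outside a proper closed subset, $Z_x$ is reduced and disjoint from $D$.
These divisors are the fibres of a finite morphism $\pi:Z\to\PP^r$, where
$Z\subset X\times\PP^r$ is the incidence variety. The fibre $Z^Q$ of $Z$ over
any point $Q\in X$ maps isomorphically onto a hyperplane. Hence
\begin{equation}\label{eq:heights}
  \sum_{P\in Z_x}h_B(P)=\deg B\cdot h(x)+O(1)
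\end{equation}
for each divisor $B$ on $X$, where the sum is over geometric points.

On $Z$, the derivative of $s_x$ along $X$ is a section of
$(K_X\otimes\mathcal L)\boxtimes\OO(1)$. It vanishes to order at least $\mu_Q-1$
along $Z^Q$. Let $R$ be its divisor of zeros, minus $\sum_Q(\mu_Q-1)Z^Q$. Then
$R$ is effective, and by~\eqref{eq:heights},
\begin{equation}\label{eq:R}
  \sum_{P\in Z_x}h_R(P,x)=(2g-2+2n-M+\deg D)\,h(x)+O(1).
\end{equation}
We claim that
\begin{equation}\label{eq:local}
  \sum_{P\in Z_x}\big(d(P)+N^{(1)}(D,P)\big)
  \le\sum_{P\in Z_x}h_R(P,x)+\sum_i\mu_iN^{(1)}(L_i,x)+O(1).
\end{equation}

Any fixed finite set of primes contributes $O(1)$ to the left side. So let $\fp$
be a prime of good reduction for all of our data, with residue characteristic
greater than $n$. We compare the contributions of $\fp$, in units of
$\log\Nm\fp$, one residue disc at a time. We work over the ring $\OO$ of
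integers of the completed maximal unramified extension of $F_\fp$, and scale $x$
to be primitive. On a disc with parameter $t$, divide $s_x$ by a coordinate
section that is a unit there. This gives a series $\phi\in\OO[[t]]$ that is
nonzero modulo $\fp$. Let $c$ be its number of zeros in the disc.

Suppose first that the disc contains no point of $D$. Then $R$ contributes
$\sum_Pv_\fp(\phi'(P))$, the valuation of the discriminant of $\OO[[t]]/(\phi)$.
This is at least the valuation of the discriminant of the normalization, which
is the contribution to the left side.

Suppose next that the disc contains a point $Q$ above $L_i$, and take $t(Q)=0$.
Then $\phi=a_0+t^{\mu_Q}\phi_0(t)$, where $a_0$ is a unit multiple of $L_i(x)$.
We may assume that $c>0$, so that $x$ meets $L_i$ at $\fp$. The ramification is
tame, so each field of degree $e$ contributes $e-1$ to the discriminant and $1$
to $N^{(1)}$. The left side thus receives exactly $c$. The local equation of $R$
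is $\phi_1=\phi'/t^{\mu_Q-1}$. Modulo $\fp$, the series $\phi$ vanishes to order
$c$ and $\phi_1$ to order at least $c-\mu_Q$. Therefore
\[
  \sum_Pv_\fp(\phi_1(P))=\operatorname{length}\OO[[t]]/(\phi,\phi_1)\ge c-\mu_Q .
\]
The remaining $\mu_Q$ is supplied by the term $\mu_iN^{(1)}(L_i,x)$. This
proves~\eqref{eq:local}.

Finally, apply Conjecture~\ref{conj} to each $P\in Z_x$. By~\eqref{eq:heights},
the left side of~\eqref{eq:local} is at least
$(2g-2+\deg D-\epsilon)h(x)-O(1)$. Comparison with~\eqref{eq:R} gives the
result.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:higher}}

Choose a rational number $\theta$ with $m^{-1/r}<\theta<(k-1)/2k$. Suppose that
$r\ge2$, and blow up the dual space at the $L_i$. Write $H$ for the hyperplane
class and $E_i$ for the exceptional divisors. Then
\[
  \Big(H-\theta\sum_iE_i\Big)^r=1-m\theta^r<0 .
\]
By Kleiman's theorem~\cite[Theorem~1.4.9]{Laz}, this class is not nef. It is
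positive on curves inside the $E_i$. So there is an irreducible curve $C$ over
$\overline F$ in the dual space whose degree $n$ and total multiplicity
$M=\sum\mu_i$ satisfy $n<\theta M$. For $r=1$ the dual line itself has this
property. In either case
\begin{equation}\label{eq:sesh}
  M(1-1/k)>2n .
\end{equation}
We may enlarge $F$ so that $C$ and its branches at the $L_i$ are defined over
it.

Let $W$ be the space of linear forms spanned by $C$. The forms $L_i$ lying on
$C$ span $W$, since otherwise B\'ezout's theorem would give $M\le n$. For $x$ as
in the theorem, let $x'$ be its image under the projection defined by $W$. For
$L_i\in C$ and all but finitely many $\fp$, the point $x'$ meets $L_i$ at $\fp$
with multiplicity
\[
  v_\fp(L_i(x))-\min_{L_j\in C}v_\fp(L_j(x)),
\]
which is divisible by $k$. Hence $N^{(1)}(L_i,x')\le h(x')/k+O(1)$.

By Proposition~\ref{prop:curve} and~\eqref{eq:sesh}, either $x'$ lies in a fixed
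proper closed subset or $h(x')$ is bounded. By Northcott's theorem the points
$x'$ are not Zariski dense. The projection is dominant, so neither are the
points $x$. \qed

\end{document}
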